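\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Densities of Self-Similar Measures from $L^1$ to $L^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
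Several of the strongest criteria for absolute continuity of a self-similar measure say nothing about its density beyond membership in $L^1$ or $L\log L$. We prove that more is always true: every absolutely continuous self-similar measure on $\R^d$ has a density in $L^q$ for some $q>1$. The admissible exponents form an interval $[1,q_*)$, and $q_*$ governs the tail of the density. No separation, arithmetic or genericity assumption is needed, and the result extends to self-conformal measures on the line, homogeneous self-affine measures and Furstenberg measures. For unbiased Bernoulli convolutions, self-similar or not, we also obtain a universal exponent: absolute continuity forces the Fourier transform into $L^6$.
\end{abstract}

\section{Introduction}

Deciding when a measure built from overlapping copies of itself has a density is one of the oldest problems of fractal geometry. The basic example is the Bernoulli convolution $\nu_\lambda$, the law of
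\begin{equation}\label{eq:bc}
\sum_{n\ge0}\pm\lambda^n\,,\qquad \lambda\in(0,1)\,,
\end{equation}
with independent fair signs. It is either singular or absolutely continuous~\cite{JW35}. It is singular when $1/\lambda$ is a Pisot number~\cite{Erd39}, and absolutely continuous for almost every $\lambda>1/2$~\cite{Sol95}; see~\cite{PSS00} for the history.

This paper concerns the next question. Suppose that a density $\rho$ exists. Can it be barely integrable, or must it lie in $L^q$ for some $q>1$? To our knowledge the answer was not known even for~\eqref{eq:bc}.

\paragraph{Absolute continuity with and without a norm bound.}
The classical proofs of absolute continuity bound a norm of $\rho$. They give bounded densities for Garsia's parameters~\cite{Gar62} and $L^2$ densities for almost all parameters~\cite{Sol95}. Building on~\cite{Hoc14,Shm14,SS16}, Shmerkin~\cite{Shm19} obtained every finite exponent outside a zero-dimensional set of $\lambda$.

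The methods that reach explicit parameters or unequal contraction ratios work differently, through entropy, smoothing across scales, or disintegration. Varj\'u~\cite{Var19} treats algebraic $\lambda$ close to $1$ and obtains $\rho\in L\log L$. The theorems of Saglietti, Shmerkin and Solomyak~\cite{SSS18}, Kittle~\cite{Kit24}, and Kittle and Kogler~\cite{KK24} assert absolute continuity alone. Our first main result (Theorem~\ref{thm:ifs}) supplies an $L^q$ density in all such situations, regardless of how absolute continuity was proved.

\paragraph{Beyond uniform contractions.}
The same gap appears for stationary measures of random M\"obius maps. Bourgain~\cite{Bou12} constructed finitely supported walks on $\mathrm{SL}_2(\R)$ with smooth Furstenberg measures, while the explicit criterion of Kittle~\cite{Kit23} gives absolute continuity only. Here a rescaled copy of the measure is not confined to a small ball. Theorem~\ref{thm:mob} covers this setting, including similarities that contract only on average.

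\paragraph{An analysis through the tail of the density.}
Peres and Solomyak~\cite{PS00} showed that the moment sums of a self-conformal measure are submultiplicative in the \emph{scale}. This determines exponential growth rates, but it cannot show that a sum stays bounded. We prove submultiplicativity in the \emph{height} of the density instead. The quantity $\int(\rho-t)_+$ tends to zero merely because $\rho$ is integrable, and submultiplicativity turns this into a power law.

Two earlier lines of work contain closely related ideas. The covering argument we use goes back to Gehring~\cite{Geh73} and Coifman and Fefferman~\cite{CF74}. The version for non-doubling weights is the weak $A_\infty$ theory of Sawyer~\cite{Saw82}, familiar from harmonic measure~\cite{BL04}. In probability, Junk~\cite{Jun22} used stopping times and convexity to show that a uniformly integrable directed polymer martingale in a bounded environment is bounded in some $L^q$, and Junk and Lacoin~\cite{JL25} found its tail. Our contribution here is to show that an overlapping stationary measure satisfies a local inequality of this kind, with its own tail on the right-hand side.

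\subsection{Contributions}

\paragraph{Higher integrability is automatic.}
For self-similar measures on $\R^d$, self-conformal measures on the line and homogeneous self-affine measures, absolute continuity implies $\rho\in L^q$ for some $q>1$ (Theorem~\ref{thm:ifs}). The improvement takes place at every exponent: for instance, $\rho\in L^2$ implies $\rho\in L^{2+\varepsilon}$ for some $\varepsilon>0$. If the critical exponent $q_*$ is finite, the set $\{\rho>t\}$ has measure $t^{-q_*+o(1)}$.

\paragraph{Random walks with bounded steps.}
The same conclusions hold for stationary measures of compactly supported walks on the M\"obius group, in every dimension (Theorem~\ref{thm:mob}). The walk need not be discrete or symmetric.

\paragraph{A universal exponent for Bernoulli convolutions.}
If the law $\nu$ of any series $\sum\pm a_n$ is not singular, then $\hat\nu\in L^p$ for all $p>3+2\sqrt2$ (Theorem~\ref{thm:rad}). This is a converse, up to a factor of three in the exponent, to the sufficient condition $\hat\nu\in L^2$ studied by Kahane and Salem~\cite{KS58}.

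\paragraph{Summary.}
For the measures~\eqref{eq:bc}, our results give the implications
\[
\hat\nu_\lambda\in L^6\quad\underset{\text{Theorem \ref{thm:rad}}}{\Longleftarrow}\quad
\nu_\lambda\text{ has a density }\rho\quad\underset{\text{Theorem \ref{thm:ifs}}}{\Longleftrightarrow}\quad
\rho\text{ exists and lies in }\bigcup_{q>1}L^q\,.
\]
We do not decide absolute continuity for any new parameter.

\subsection{Notation and organization}

We write $m$ for Lebesgue measure on $\R^d$, or for normalized surface measure on the unit sphere $\Sp^d\subset\R^{d+1}$. Balls are closed, and $\kappa B$ is the ball with the same center as $B$ and $\kappa$ times its radius. The pushforward of $\nu$ by $g$ is $g\nu$, and $\hat\nu(\xi)=\int e^{i\langle\xi,x\rangle}\dd\nu(x)$.

Section~\ref{sec:setup} introduces the measures. Section~\ref{sec:results} states the results and Section~\ref{sec:apps} applies them. Section~\ref{sec:overview} explains the arguments, which are carried out in Section~\ref{sec:proofs} and the Appendix. Section~\ref{sec:conclusion} lists open questions.

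\section{Stationary measures and their tails}\label{sec:setup}

For a probability measure $\nu=\rho\,m$ and $t>0$, define
\begin{equation}\label{eq:psi}
\Psi(t):=\int(\rho-t)_+\dd m=\sup_{F\text{ Borel}}\{\nu(F)-t\,m(F)\}\,.
\end{equation}
This function is non-increasing, at most $1$, and tends to $0$ at infinity. By Fubini's theorem,
\begin{equation}\label{eq:moments}
\int\rho^q\dd m=q\,(q-1)\int_0^\infty t^{q-2}\,\Psi(t)\dd t\,,\qquad q>1\,.
\end{equation}

\begin{definition}
A density $\rho$ has \emph{critical exponent} $q_*\in(1,\infty]$ if both of the following hold.
\begin{enumerate}
\item For $1\le q<\infty$, we have $\rho\in L^q(m)$ if and only if $q<q_*$.
\item If $q_*<\infty$, then $m\{\rho>t\}=t^{-q_*+o(1)}$ as $t\to\infty$, and $\Psi(t)\ge c\,t^{1-q_*}$ for some $c>0$ and all large $t$.
\end{enumerate}
\end{definition}

\subsection{Iterated function systems}

Let $f_1,\dots,f_k$ be contractions and let $p_1,\dots,p_k$ be positive weights with sum $1$. There is a unique probability measure with $\nu=\sum_ip_i\,f_i\nu$, and its support $K$ is compact~\cite{Hut81}. We consider three classes.
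\begin{itemize}
\item[(S)] \emph{Self-similar:} the $f_i$ are similarities of $\R^d$ with ratios $r_i\in(0,1)$.
\item[(C)] \emph{Self-conformal on the line:} the $f_i$ are $C^{1+\beta}$ maps of a compact interval $I$ into itself, for some $\beta>0$, with $0<|f_i'|<1$.
\item[(A)] \emph{Homogeneous self-affine:} $f_i(x)=Ax+b_i$ on $\R^d$, with $A$ invertible and of spectral radius less than $1$.
\end{itemize}
The pieces $f_i(K)$ may overlap arbitrarily. In each class $\nu$ is either singular or absolutely continuous, because its absolutely continuous part satisfies the same equation.

For a word $w=i_1\cdots i_n$, put $f_w=f_{i_1}\circ\dots\circ f_{i_n}$ and $p_w=p_{i_1}\cdots p_{i_n}$. A \emph{cut set} is a finite set $\mathcal W$ of words containing exactly one prefix of each infinite word. For any cut set, $\nu=\sum_{w\in\mathcal W}p_w\,f_w\nu$.

\subsection{Random walks on the M\"obius group}

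Let $\mathcal G$ be the group of M\"obius transformations of the closed unit ball of $\R^{d+1}$, acting on $\Sp^d$. The sets $\{g:|g(0)|\le a\}$ with $a<1$ are compact. The density of $gm$ is the hyperbolic Poisson kernel~\cite{Nic89},
\begin{equation}\label{eq:poisson}
J_g(x):=\frac{\mathrm d(gm)}{\mathrm dm}(x)=\Bigl(\frac{1-|g(0)|^2}{|x-g(0)|^2}\Bigr)^d\,,
\qquad\text{and}\qquad J_{gh}(x)=J_h(g^{-1}x)\,J_g(x)\,.
\end{equation}
Given a probability measure $\mu$ on $\mathcal G$, a probability measure $\nu$ on $\Sp^d$ is \emph{$\mu$-stationary} if $\nu=\int g\nu\dd\mu(g)$. For $d=1$ and $d=2$, this includes the Furstenberg measures of walks on $\mathrm{SL}_2(\R)$ and $\mathrm{SL}_2(\mathbb C)$.

\subsection{Rademacher series and reverse hypercontractivity}

Let $a_n\in\R^d$ satisfy $\sum|a_n|^2<\infty$, and let $\varepsilon_n$ be independent fair signs. The law $\nu$ of the \emph{Rademacher series} $\sum a_n\varepsilon_n$ has Fourier transform $\hat\nu(\xi)=\prod_n\cos\langle a_n,\xi\rangle$.

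For $\theta\in[0,1]$, let $T_\theta f(x)=\E f(y)$, where the signs $y_n$ are independent with $\E y_n=\theta x_n$. For $f\ge0$ and $r\neq0$, write $\|f\|_r=(\E f^r)^{1/r}$ under the uniform measure. We use the following inequality of Borell.

\begin{theorem}[{\cite{Bor82}; see also \cite{MORSS06}}]\label{thm:borell}
Let $f:\{\pm1\}^n\to[0,\infty)$, let $r<0<s<1$, and suppose that $\theta^2\le(1-s)/(1-r)$. Then $\|T_\theta f\|_r\ge\|f\|_s$.
\end{theorem}

\section{Main results on densities}\label{sec:results}

\subsection{Uniformly contracting case}

\begin{theorem}\label{thm:ifs}
Let $\nu$ belong to one of the classes \textup{(S)}, \textup{(C)} or \textup{(A)}. If $\nu$ is absolutely continuous, then its density has a critical exponent $q_*\in(1,\infty]$. In particular, the density lies in $L^q$ for some $q>1$.
\end{theorem}

The exponent depends on the measure, and it can be arbitrarily close to $1$ (Example~\ref{ex:near1}).

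\subsection{M\"obius case}

\begin{theorem}\label{thm:mob}
Let $\mu$ be a compactly supported probability measure on $\mathcal G$ whose support lies in no compact subgroup. Then the density of every absolutely continuous $\mu$-stationary measure on $\Sp^d$ has a critical exponent $q_*\in(1,\infty]$.
\end{theorem}

Stereographic projection turns similarities of $\R^d$ into M\"obius maps, and it identifies surface measure with a multiple of $(1+|x|^2)^{-d}\dd x$. A similarity of ratio different from $1$ lies in no compact subgroup. Theorem~\ref{thm:mob} therefore has the following special case, in which some of the maps may expand.

\begin{corollary}\label{cor:avg}
Let $\mu$ be a compactly supported probability measure on the similarity group of $\R^d$ that is not supported on isometries. If a $\mu$-stationary probability measure on $\R^d$ has a density $\rho$, then for some $q>1$,
\[
\int_{\R^d}\rho(x)^q\,(1+|x|^2)^{d(q-1)}\dd x<\infty\,.
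\]
\end{corollary}

\subsection{Rademacher case}

Theorem~\ref{thm:ifs} and the Hausdorff--Young inequality give $\hat\nu\in L^p$ for a finite $p$ that depends on $\nu$. For fair signs the exponent can be made universal, and self-similarity is not needed.

\begin{theorem}\label{thm:rad}
Let $\nu$ be the law of a Rademacher series in $\R^d$. If $\nu$ is not singular, then $\hat\nu\in L^p(\R^d)$ for every $p>3+2\sqrt2\approx5.83$.
\end{theorem}

\begin{corollary}\label{cor:powers}
Let $\nu$ be the law of a Rademacher series and let $k\ge1$ be an integer. Then
\[
\hat\nu\in L^{2k}\ \Longrightarrow\ \nu^{*k}\ll m\ \Longrightarrow\ \hat\nu\in L^{6k}\ \Longrightarrow\ \nu^{*6k}\text{ has a bounded continuous density.}
\]
Moreover, if $\nu_\lambda$ is absolutely continuous, then $\nu_{\lambda^{1/k}}$ has an $L^2$ density for $k\ge3$, and a bounded continuous density for $k\ge6$.
\end{corollary}

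Thus a Rademacher series has an absolutely continuous convolution power if and only if its Fourier transform lies in some $L^p$ with $p<\infty$.

\section{Applications}\label{sec:apps}

\subsection{Densities of known absolutely continuous measures}

Table~\ref{tab} lists absolute continuity theorems to which our results apply directly. For example, fix distinct reals $b_1,\dots,b_k$ and weights $p_1,\dots,p_k$. By~\cite{SSS18}, the self-similar measure of the maps $x\mapsto r_ix+b_i$ is absolutely continuous for almost every $(r_1,\dots,r_k)\in(0,1)^k$ such that $\sum p_i\log(1/p_i)>\sum p_i\log(1/r_i)$. By Theorem~\ref{thm:ifs}, each of these measures has an $L^q$ density for some $q>1$.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Source & Measures & Stated density & $L^q$ for some $q>1$ by\\
\hline
\cite{Var19} & Bernoulli, algebraic $\lambda$ near $1$ & $L\log L$ & Theorem~\ref{thm:ifs}\\
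\cite{SSS18} & typical, unequal ratios & $L^1$ & Theorem~\ref{thm:ifs}\\
\cite{Kit24} & exponentially separated & $L^1$ & Theorem~\ref{thm:ifs}\\
\cite{KK24} & contracting on average & $L^1$ & Corollary~\ref{cor:avg}\\
\cite{Kit23} & Furstenberg measures & $L^1$ & Theorem~\ref{thm:mob}\\
\hline
\end{tabular}
\caption{Families of absolutely continuous measures and the integrability of their densities. Each row refers to the measures satisfying the hypotheses of the cited paper.}\label{tab}
\end{table}

\subsection{Tests for singularity}

In class (S), let $\mu=\sum_ip_i\delta_{f_i}$, and let $r_g$ be the ratio of a similarity $g$. The convolution power $\mu^{*n}$ records exact overlaps. Set
\[
M_n(q):=\sum_g\mu^{*n}(g)^q\,r_g^{-d(q-1)}\,.
\]

\begin{corollary}\label{cor:sing}
If a self-similar measure is absolutely continuous, then there is $q>1$ such that $M_n(q)\le1$ for all $n$. If $\int|\hat\nu_\lambda|^6=\infty$, then $\nu_\lambda$ is singular.
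\end{corollary}

\begin{proof}
Take $q\in(1,q_*)$ and let $\rho_g$ be the density of $g\nu$. Then $\rho=\sum_g\mu^{*n}(g)\rho_g$ and $\int\rho_g^q=r_g^{-d(q-1)}\int\rho^q$. Since $(\sum u_j)^q\ge\sum u_j^q$ for $u_j\ge0$, we get $\int\rho^q\ge M_n(q)\int\rho^q$, and $\int\rho^q$ is finite and positive. The second claim is Theorem~\ref{thm:rad}.
\end{proof}

The usual entropy obstruction is the derivative of the first condition at $q=1$. The second test contains Erd\H os's test $\hat\nu_\lambda\not\to0$, because a uniformly continuous function in $L^6$ vanishes at infinity.

\subsection{Examples}

\begin{example}[exponents close to $1$]\label{ex:near1}
Give the signs in~\eqref{eq:bc} probabilities $p=1/3$ and $1-p$. Put $\lambda_1=p^p(1-p)^{1-p}$, and for $q>1$ put $\lambda_q=(p^q+(1-p)^q)^{1/(q-1)}>\lambda_1$. Peres and Solomyak~\cite{PS98} proved absolute continuity for almost every $\lambda\in(\lambda_1,1)$. For $\lambda<\lambda_q$ we have $M_1(q)>1$, so the proof of Corollary~\ref{cor:sing} excludes an $L^q$ density. Hence $1<q_*\le q$ for almost every $\lambda\in(\lambda_1,\lambda_q)$.
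\end{example}

\begin{example}[unbounded steps]
Let $U$ be uniform on $[0,1]$. Let $R\in(0,1]$ be independent of $U$, with $\PP(R\le a)=\log^{-2}(e/a)$, so that $\E\log(1/R)<\infty$. The random similarity $x\mapsto R\,(x+U)/2$ preserves $[0,1]$, and its stationary measure is absolutely continuous because $U$ is. However, $\nu([0,a])\ge\log^{-2}(e/a)$, whereas an $L^q$ density would give $\nu([0,a])=O(a^{1-1/q})$. So compact support in Theorem~\ref{thm:mob} cannot be replaced by a finite logarithmic moment.
\end{example}

\section{Technical overview}\label{sec:overview}

\subsection{Comparing the measure with its own tail}

On a ball $B$, a self-similar measure is a sum of copies of itself of about the size of $B$. The copies that meet $B$ lie in $2B$, so their total weight is at most $\nu(2B)$. We know nothing about their relative positions. By convexity, however, averaging them cannot produce a heavier tail than a single copy has. This gives an inequality of the form
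\begin{equation}\label{eq:LT}\tag{$\mathsf{LT}$}
\int_B\Bigl(\rho-\Lambda s\,\frac{\nu(\kappa B)}{m(B)}\Bigr)_+\dd m\le\Lambda\,\nu(\kappa B)\,\Psi(s)\qquad\text{for all }s>0\,.
\end{equation}
We say that $\nu$ satisfies the \emph{local tail bound} if there are $\kappa,\Lambda\ge1$ and $r_0>0$ such that~\eqref{eq:LT} holds for every ball of radius at most $r_0$.

Applying~\eqref{eq:LT} on the largest balls where the average density is of order $t$ yields $\Psi(Cst)\le C\,\Psi(s)\,\Psi(t)$. Fekete's subadditivity argument then produces the critical exponent.

For M\"obius maps, we stop the random walk when it first comes near $B$ in hyperbolic space. Since the steps are bounded, the stopped copy of $\nu$ is not too concentrated on $B$. It also puts half of its mass in $\kappa B$, which bounds the probability of stopping.

\subsection{Removing a truncation via reverse hypercontractivity}

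If $X=\sum a_n\varepsilon_n$ is not singular, then its law has a bounded density after restriction to an event of positive probability. To remove the restriction, we add two-sided geometric noise to each sign. Given the noisy digits, the signs look exactly like the output of a binary symmetric channel. Theorem~\ref{thm:borell} then shows that the conditional probability of the event has a negative moment, and so the noisy series has an $L^q$ density.

The noise is removed at the end by comparing Fourier transforms, in the manner of Hal\'asz~\cite{Hal77}. A Gaussian reverse H\"older inequality is used for a related purpose in~\cite{Blocks}, to compare Hellinger affinities with second moments in signal detection.

\section{Proofs and further technical details}\label{sec:proofs}

\subsection{From the local tail bound to a power law}

In this subsection the space is $\R^d$ or $\Sp^d$, with a metric inducing the usual topology. We assume that $v(r):=m(B(x,r))$ does not depend on $x$, lies in $(0,\infty)$, and satisfies $\sup_rv(2r)/v(r)<\infty$. The $5r$-covering lemma and the Lebesgue differentiation theorem hold in this setting~\cite[Chapter~1]{Hei01}.

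\begin{proposition}\label{prop:submult}
If $\nu=\rho\,m$ satisfies the local tail bound, then there are $C\ge2$ and $t_0\ge1$ such that
\[
\Psi(Cst)\le C\,\Psi(s)\,\Psi(t)\qquad\text{for all }s,t\ge t_0\,.
\]
\end{proposition}

\begin{proof}
Let $D=\sup_rv(5\kappa r)/v(r)$, $C=2\Lambda D$ and $t_0=\max\{1,1/v(r_0/5)\}$. Fix $s,t\ge t_0$.

Let $x$ be a Lebesgue point with $\rho(x)>2t$, and consider the radii $r$ for which $\nu(B(x,r))>2t\,v(r)$. All small radii qualify. No radius $r\ge r_0/5$ does, since there $2t\,v(r)\ge1$. Choose a qualifying radius $r_x$ that exceeds half of their supremum. Then $B_x:=B(x,r_x)$ satisfies $5r_x\le r_0$ and
\begin{equation}\label{eq:stop}
\nu(B_x)>2t\,m(B_x)\,,\qquad \nu(5\kappa B_x)\le2t\,m(5\kappa B_x)\le2Dt\,m(B_x)\,.
\end{equation}
By the covering lemma, there are countably many disjoint balls $B_j$ among the $B_x$ such that the balls $5B_j$ cover $\{\rho>2t\}$ up to a null set.

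Apply~\eqref{eq:LT} to $5B_j$. By the second part of~\eqref{eq:stop}, the level subtracted from $\rho$ is at most $Cst$. Therefore
\[
\int_{5B_j}(\rho-Cst)_+\dd m\le Ct\,m(B_j)\,\Psi(s)\,.
\]
By the first part of~\eqref{eq:stop},
\[
t\,m(B_j)\le\nu(B_j)-t\,m(B_j)\le\int_{B_j}(\rho-t)_+\dd m\,.
\]
Since $Cst\ge2t$, the balls $5B_j$ cover $\{\rho>Cst\}$ up to a null set. Summing over $j$, and using that the $B_j$ are disjoint, proves the claim.
\end{proof}

\begin{proposition}\label{prop:exponent}
If $\nu=\rho\,m$ satisfies the local tail bound, then $\rho$ has a critical exponent $q_*\in(1,\infty]$.
\end{proposition}

\begin{proof}
If $\rho$ is bounded, take $q_*=\infty$. Otherwise $\Psi>0$ everywhere. For $u\ge u_0:=\log(Ct_0)>0$, put $\phi(u)=\log\bigl(C\,\Psi(e^u/C)\bigr)$. This function is non-increasing and tends to $-\infty$. By Proposition~\ref{prop:submult}, it is subadditive. Define
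\[
\alpha:=-\inf_{u\ge u_0}\frac{\phi(u)}u\in(0,\infty]\,.
\]
For $u'\ge u\ge u_0$ we have $\phi(u')\le\lfloor u'/u\rfloor\,\phi(u)$. Hence $\limsup_{u'\to\infty}\phi(u')/u'\le\phi(u)/u$ for each $u$, and so
\[
\frac{\log\Psi(t)}{\log t}\longrightarrow-\alpha\qquad\text{as }t\to\infty\,.
\]
If $\alpha<\infty$, the definition of $\alpha$ also gives $\Psi(t)\ge C^{-1-\alpha}\,t^{-\alpha}$ for $t\ge t_0$. By~\eqref{eq:moments}, $\rho\in L^q$ if and only if $q<q_*:=1+\alpha$.

It remains to estimate the level sets when $\alpha<\infty$. The upper bound follows from $m\{\rho>2t\}\le\Psi(t)/t$. For the lower bound, fix $\eta>0$ and note that
\[
\Psi(t)\le t^{1+\eta}\,m\{\rho>t\}+\Psi(t^{1+\eta})\,.
\]
For large $t$ the last term is at most $\Psi(t)/2$, because $\alpha>0$. Thus $m\{\rho>t\}\ge t^{-1-\alpha-\eta+o(1)}$, and $\eta$ is arbitrary.
\end{proof}

The next lemma is how we verify~\eqref{eq:LT}.

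\begin{lemma}\label{lem:mixture}
Let $\nu=\rho\,m$ be carried by a Borel set $K$, let $B$ be a ball, and let $b>0$. Let $\sigma$ be a finite measure on a family of maps, with total mass $|\sigma|$. Suppose that for every Borel set $F\subseteq B$,
\[
\nu(F)=\int\nu(g^{-1}F)\dd\sigma(g)\,,\qquad\text{and}\qquad m(K\cap g^{-1}F)\le b\,m(F)\quad\text{for $\sigma$-a.e.\ }g\,.
\]
Then $\int_B(\rho-sb\,|\sigma|)_+\dd m\le|\sigma|\,\Psi(s)$ for all $s>0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:psi}, $\nu(g^{-1}F)\le\Psi(s)+s\,m(K\cap g^{-1}F)\le\Psi(s)+sb\,m(F)$. Integrating in $g$ gives $\nu(F)-sb\,|\sigma|\,m(F)\le|\sigma|\,\Psi(s)$. Now take $F=B\cap\{\rho>sb\,|\sigma|\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ifs}}

We use the Euclidean metric in classes (S) and (C), and the metric of Lemma~\ref{lem:metric} in class (A). We claim that there are $r_0>0$ and $\Lambda\ge1$ such that, for every $r\le r_0$, some cut set $\mathcal W$ satisfies
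\begin{equation}\label{eq:cut}
\diam f_w(K)\le r\,,\qquad m(K\cap f_w^{-1}F)\le\frac{\Lambda}{v(r)}\,m(F)\qquad\text{for all }w\in\mathcal W\text{ and all Borel }F\,.
\end{equation}

Assume the claim, and let $B$ be a ball of radius $r\le r_0$. Let $\sigma=\sum p_w\,\delta_{f_w}$, where the sum is over those $w\in\mathcal W$ for which $f_w(K)$ meets $B$. The other words contribute nothing to $\nu$ on $B$. Each retained piece $f_w(K)$ lies in $2B$, so $|\sigma|\le\nu(2B)$. Lemma~\ref{lem:mixture} with $b=\Lambda/m(B)$ gives~\eqref{eq:LT} with $\kappa=2$, and Proposition~\ref{prop:exponent} proves the theorem.

We now check~\eqref{eq:cut}. Put $\Delta=\max\{1,\diam K\}$.

\paragraph{Class (S).}
Let $r\le1/2$, and let $r_w$ be the ratio of $f_w$. Take the minimal words with $r_w\Delta\le r$. Minimality gives $r_w\ge r\min_ir_i/\Delta$. Since $m(f_w^{-1}F)=r_w^{-d}\,m(F)$, the claim follows.

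\paragraph{Class (C).}
The functions $\log|f_i'|$ are H\"older and the maps contract uniformly. Summing a geometric series along the chain rule gives a constant $C_0$ with $\sup_I|f_w'|\le C_0\inf_I|f_w'|$ for all words $w$.

Let $r\le|I|/2$, and take the minimal words with $|I|\sup_I|f_w'|\le r$. If $w^-$ is $w$ without its last letter, then
\[
\inf_I|f_w'|\ge\inf_I|f_{w^-}'|\cdot\min_i\inf_I|f_i'|\ge\frac{r}{C_0\,|I|}\,\min_i\inf_I|f_i'|\,.
\]
The claim follows by a change of variables.

\paragraph{Class (A).}
By Lemma~\ref{lem:metric}, each $f_i$ multiplies distances by $\gamma\in(0,1)$, and $v(\gamma r)=|\det A|\,v(r)$. Let $r\le1/2$, and take all words of length $n$, where $n$ is least with $\gamma^n\Delta\le r$. Then $r\le\gamma^{n-1}\Delta$, so
\[
m(f_w^{-1}F)=|\det A|^{-n}\,m(F)=\frac{v(\Delta/\gamma)}{v(\gamma^{n-1}\Delta)}\,m(F)\le\frac{v(\Delta/\gamma)}{v(r)}\,m(F)\,.
\]
This completes the proof.\qed

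\subsection{Proof of Theorem~\ref{thm:mob}}

Give $\Sp^d$ the Euclidean metric of $\R^{d+1}$, so that $v(r)\le c_dr^d$ for all $r$. Let $\nu=\rho\,m$ be stationary, and put
\[
\omega(\delta):=\sup\{\nu(F):m(F)\le\delta\}\,,\qquad L:=\sup_{h\in\supp\mu}\ \sup_{x\in\Sp^d}J_h(x)\,.
\]
Absolute continuity gives $\omega(\delta)\to0$ as $\delta\to0$, and compact support gives $L<\infty$. For every $g\in\mathcal G$ and every Borel set $F$,
\begin{equation}\label{eq:omega}
g\nu(F)\le\omega\Bigl(\int_FJ_g\dd m\Bigr)\,.
\end{equation}

Let $g_1,g_2,\dots$ be independent with law $\mu$, and set $G_n=g_1\cdots g_n$ and $Z_n=G_n(0)$. Fix a ball $B=B(x_0,r)$ with $r\le1/4$, and define the stopping time
\[
\tau:=\inf\{n\ge0:|Z_n-x_0|\le2r\}\,.
\]
Since $Z_0=0$, we have $\tau\ge1$. By stationarity, $G_n\nu(F)$ is a bounded martingale for each Borel set $F$. Hence
\begin{equation}\label{eq:optional}
\nu(F)=\E[\one_{\tau\le n}\,G_\tau\nu(F)]+\E[\one_{\tau>n}\,G_n\nu(F)]\,.
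\end{equation}

\paragraph{The stopped copies are not too concentrated.}
Suppose that $n<\tau$ and $x\in B$. Then $|x-Z_n|>r$ and $1-|Z_n|^2\le2\,(1-|Z_n|)\le2\,|x-Z_n|$. By~\eqref{eq:poisson},
\begin{equation}\label{eq:before}
J_{G_n}(x)\le\min\Bigl\{\frac2r\,,\ \frac{2\,(1-|Z_n|)}{r^2}\Bigr\}^d\,.
\end{equation}
Apply this with $n=\tau-1$ and use the second identity in~\eqref{eq:poisson}. On the event $\{\tau<\infty\}$ we obtain
\begin{equation}\label{eq:at}
\sup_BJ_{G_\tau}\le L\,(2/r)^d\le\frac{\Lambda_0}{m(B)}\,,\qquad\Lambda_0:=2^dc_dL\,.
\end{equation}

\paragraph{The probability of stopping is controlled by $\nu$.}
On $\{\tau<\infty\}$ we have $1-|Z_\tau|^2\le4r$. If $\kappa\ge4$ and $x\notin\kappa B$, then $|x-Z_\tau|\ge|x-x_0|/2$. Summing over dyadic annuli,
\[
\int_{\Sp^d\setminus\kappa B}J_{G_\tau}\dd m\le(16r)^d\int_{\Sp^d\setminus\kappa B}|x-x_0|^{-2d}\dd m(x)\le C_d\,\kappa^{-d}\,.
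\]
Fix $\kappa\ge4$ with $\omega(C_d\kappa^{-d})\le1/2$. This choice does not depend on $B$. By~\eqref{eq:omega}, $G_\tau\nu(\kappa B)\ge1/2$. Taking $F=\kappa B$ in~\eqref{eq:optional} and letting $n\to\infty$ gives
\begin{equation}\label{eq:hit}
\PP(\tau<\infty)\le2\,\nu(\kappa B)\,.
\end{equation}

\paragraph{The walks that never stop contribute nothing on $B$.}
Let $F\subseteq B$ and $a<1$. By~\eqref{eq:omega} and~\eqref{eq:before}, the last term of~\eqref{eq:optional} is at most
\[
\PP(|Z_n|\le a)+\omega\bigl((2\,(1-a)/r^2)^d\bigr)\,.
\]
By Lemma~\ref{lem:escape}, $\liminf_n\PP(|Z_n|\le a)=0$. Letting $a\to1$ shows that the last term of~\eqref{eq:optional} has lower limit $0$. The first term increases with $n$, so
\[
\nu(F)=\E[\one_{\tau<\infty}\,G_\tau\nu(F)]\qquad\text{for all Borel }F\subseteq B\,.
\]

\paragraph{Finishing the proof.}
Let $\sigma$ be the law of $G_\tau$ restricted to $\{\tau<\infty\}$. By~\eqref{eq:at} and the last display, Lemma~\ref{lem:mixture} applies with $K=\Sp^d$ and $b=\Lambda_0/m(B)$. By~\eqref{eq:hit}, $|\sigma|\le2\,\nu(\kappa B)$. This proves~\eqref{eq:LT} with $\Lambda=2\max\{1,\Lambda_0\}$ and $r_0=1/4$, and Proposition~\ref{prop:exponent} concludes.\qed

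\subsection{Proof of Theorem~\ref{thm:rad} and Corollary~\ref{cor:powers}}

Let $X=\sum a_n\varepsilon_n$ have law $\nu$. Since $\nu$ is not singular, there are a Borel set $E$ and a constant $M$ such that
\[
\delta:=\nu(E)>0\qquad\text{and}\qquad\nu(E\cap F)\le M\,m(F)\quad\text{for all Borel }F\,.
\]
Let $f=\one\{X\in E\}$, viewed as a function of $\varepsilon\in\{\pm1\}^\N$.

Fix $q\in(1,2]$ and $c>q-1$. Define $\theta,w\in(0,1)$ by
\[
\theta^2=\frac1{1+c}\,,\qquad\theta=\frac{1-w}{1+w}\,.
\]
Let $N_n$ be independent integer-valued random variables, independent of the signs, with $\PP(N_n=j)=\theta\,w^{|j|}$ for $j\in\Z$. Put
\[
S_n:=\varepsilon_n+2N_n\,,\qquad W:=2\sum_na_nN_n\,,\qquad Y:=\sum_na_nS_n=X+W\,.
\]
These series converge almost surely, since their terms are independent and centered with summable variances.

\begin{lemma}\label{lem:noisy}
The law of $Y$ has a density in $L^q(\R^d)$.
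\end{lemma}

\begin{proof}
For an odd integer $j$ and a sign $e$, the probability $\PP(\varepsilon_n=e,\,S_n=j)$ equals $\frac12\theta\,w^{|j-e|/2}$. Given $S_n$, the sign $\varepsilon_n$ therefore equals $\sgn S_n$ with probability $1/(1+w)$, so that $\E[\varepsilon_n\mid S_n]=\theta\sgn S_n$. The signs $\sgn S_n$ are independent and fair. Hence
\[
\E[f\mid S]=T_\theta f(\sgn S)\,.
\]

Let $s=1-q\theta^2$, which lies in $(0,1)$ because $c>q-1$. Let $f_n=\E[f\mid\varepsilon_1,\dots,\varepsilon_n]$. Jensen's inequality gives $\|f_n\|_s\ge\|f\|_s=\delta^{1/s}$. By Theorem~\ref{thm:borell} with $r=1-q$,
\[
\E(T_\theta f_n)^{1-q}\le\delta^{-(q-1)/s}\,.
\]
The functions $T_\theta f_n$ form a martingale converging almost surely to $T_\theta f$. By Fatou's lemma, the same bound holds for $T_\theta f$.

Write $H(Y)=\E[f\mid Y]$. Since $Y$ is a function of $S$, the conditional Jensen inequality gives
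\begin{equation}\label{eq:neg}
\E\,H(Y)^{1-q}\le\delta^{-(q-1)/s}\,.
\end{equation}
In particular, $H(Y)>0$ almost surely. On the other hand, $W$ is independent of $X$, so for every Borel set $F$,
\[
\E[H(Y)\,\one_F(Y)]=\PP(X\in E,\ X+W\in F)=\E\,\nu\bigl(E\cap(F-W)\bigr)\le M\,m(F)\,.
\]
It follows that $Y$ has a density $u$, and that $u(Y)\le M/H(Y)$ almost surely. By~\eqref{eq:neg},
\[
\int u^q\dd m=\E\,u(Y)^{q-1}\le M^{q-1}\,\delta^{-(q-1)/s}<\infty\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
Since $4w/(1-w)^2=\theta^{-2}-1=c$, summing the geometric series gives
\[
\E\,e^{2iN_nx}=\frac{(1-w)^2}{(1-w)^2+4w\sin^2x}=\frac1{1+c\sin^2x}\ge e^{-c\sin^2x}\ge|\cos x|^{2c}\,.
\]
Take $x=\langle a_n,\xi\rangle$ and multiply over $n$. The density $u$ of $Y$ then satisfies
\[
|\hat u(\xi)|\ge|\hat\nu(\xi)|^{1+2c}\,.
\]
By Lemma~\ref{lem:noisy} and the Hausdorff--Young inequality, $\hat u\in L^{q/(q-1)}$. Thus $\hat\nu\in L^p$ for $p=(1+2c)\,q/(q-1)$. As $c$ ranges over $(q-1,\infty)$, this covers every $p>q\,(2q-1)/(q-1)$. For $q=1+1/\sqrt2$, this lower bound equals $(1+\sqrt2)^2=3+2\sqrt2$.
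\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
The first implication is Plancherel's theorem, and the third is Fourier inversion. For the second, repeat each coefficient $k$ times. The resulting Rademacher series has law $\nu^{*k}$, and Theorem~\ref{thm:rad} applies to it with $p=6$.

For the last statement, group the terms of the series by their index modulo $k$ to get
\[
\hat\nu_{\lambda^{1/k}}(\xi)=\prod_{j=0}^{k-1}\hat\nu_\lambda(\lambda^{j/k}\xi)\,.
\]
Each factor is bounded by $1$ and lies in $L^6$. By H\"older's inequality, the product lies in $L^2$ for $k\ge3$ and in $L^1$ for $k\ge6$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For the stationary measures considered here, absolute continuity always comes with a power-law bound on the tail of the density. One may therefore prove absolute continuity by any method and obtain an $L^q$ estimate afterwards. Conversely, singularity follows from the failure of every such estimate. Several questions remain.
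\begin{itemize}
\item Does Theorem~\ref{thm:ifs} hold for self-affine measures with different linear parts, or Theorem~\ref{thm:mob} in higher rank? Our covering argument needs all copies of the measure to be adapted to one family of balls.
\item For an absolutely continuous self-similar measure, is $q_*$ the supremum of the $q$ for which the $L^q$ dimension is full? If so, the results of~\cite{Shm19} would determine $q_*$ in many explicit cases.
\item What is the best exponent in Theorem~\ref{thm:rad}? Is $q_*$ bounded away from $1$ over all absolutely continuous unbiased Bernoulli convolutions $\nu_\lambda$?
\end{itemize}

\appendix
\section{Additional technical lemmas}

Both lemmas below are standard. We include the short proofs.

\begin{lemma}\label{lem:metric}
Let $A$ be an invertible $d\times d$ matrix of spectral radius less than $1$. There are $\gamma\in(0,1)$ and a translation-invariant metric on $\R^d$, inducing the usual topology, under which $A$ multiplies distances by $\gamma$. Its balls have finite positive volume, $v(\gamma r)=|\det A|\,v(r)$, and $\sup_rv(2r)/v(r)<\infty$.
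\end{lemma}

\begin{proof}
Choose a norm for which $\gamma:=\|A\|<1$, and put
\[
\mathcal N(x):=\sup_{n\in\Z}\ \gamma^n\min\{1,\|A^{-n}x\|\}\,.
\]
The terms with $n\le0$ are at most $\|x\|$, and those with $n\ge0$ are at most $\gamma^n$. So $\mathcal N$ is finite, and $\mathcal N(x)\to0$ as $x\to0$. It is also even, subadditive and positive away from $0$, and $\mathcal N(Ax)=\gamma\,\mathcal N(x)$. Take $\mathcal N(x-y)$ as the metric.

If $\mathcal N(x)\le r<\gamma^n$, then $\|A^{-n}x\|<1$. Hence balls are bounded, and they shrink to their centers as $r\to0$. Finally, $B(0,\gamma r)=A\,B(0,r)$, which gives the scaling of $v$ and the doubling property.
\end{proof}

\begin{lemma}\label{lem:escape}
Let $\mu$ be a probability measure on $\mathcal G$ whose support lies in no compact subgroup. Then $\frac1N\sum_{n<N}\mu^{*n}(Q)\to0$ for every compact set $Q\subset\mathcal G$.
\end{lemma}

\begin{proof}
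Let $\pi$ be the left regular representation on $L^2(\mathcal G)$, and let $P=\int\pi(g)\dd\mu(g)$, which is a contraction. If $P\varphi=\varphi$, then equality in the Cauchy--Schwarz inequality and continuity give $\pi(g)\varphi=\varphi$ for all $g\in\supp\mu$. The stabilizer of a nonzero vector is a compact subgroup, because $\langle\pi(g)\varphi,\varphi\rangle$ vanishes at infinity. Hence $\varphi=0$.

By the mean ergodic theorem, $\frac1N\sum_{n<N}P^n\to0$ strongly. If $V$ is a compact neighborhood of the identity, with Haar measure $|V|$, then $\langle P^n\one_V,\one_{QV}\rangle\ge|V|\,\mu^{*n}(Q)$. The claim follows.
\end{proof}

\end{document}
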